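\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dist}{\mathsf d}
\newcommand{\dd}{\mathrm d}
\newcommand{\Lv}{\mathcal L}
\newcommand{\Hd}{\mathcal H}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Rem}{\mathbf R}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}

\title{\bf The geodesic flow on metric measure spaces\\ via the ABP estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
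We solve the initial value problem for geodesics on $\RCD(K,N)$ spaces. Almost every tangent vector is the velocity of a canonical geodesic. The resulting local flow is approximately differentiable, symplectic, and preserves the Liouville measure. On non-collapsed spaces without boundary the flow is complete, and it is stable under Gromov--Hausdorff convergence. This extends to lower Ricci bounds a theorem of Kapovitch--Lytchak--Petrunin and Bru\`e--Mondino--Semola on Alexandrov spaces. The main tool is the Alexandroff--Bakelman--Pucci (ABP) estimate, from which we also deduce Alexandrov's second differentiability theorem on $\RCD(K,N)$ spaces.
\end{abstract}

\tableofcontents

\section{Introduction}

On a Riemannian manifold, the ABP estimate of Cabr\'e \cite{Cab} and Wang--Zhang \cite{WZ} is proved by differentiating the map $x\mapsto\exp_x(t\nabla u(x))$ along Jacobi fields. On $\RCD(K,N)$ spaces it was established by Mondino--Semola \cite{MS} and Gigli \cite{G23}, and a sharp form was given by Han \cite{Han}. All three proofs avoid the exponential map. As explained in \cite{MS,Han}, neither Jacobi fields nor the underlying initial value problem were available in this setting. This leaves a basic question.
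\begin{quote}
\emph{Under a synthetic lower Ricci bound, does a tangent vector determine a geodesic? Do these geodesics form a flow, and does Liouville's theorem hold for it?}
\end{quote}

Already on convex surfaces the answer can be positive only almost everywhere. For Alexandrov spaces without boundary, the existence of infinite geodesics was asked by Perelman--Petrunin \cite{PP}. Kapovitch--Lytchak--Petrunin \cite{KLP} constructed a complete, measure-preserving geodesic flow under the assumption that the metric-measure boundary vanishes, and Bru\`e--Mondino--Semola \cite{BMS} verified this assumption. The theorem of \cite{BMS} holds on non-collapsed $\RCD$ spaces. The construction in \cite{KLP}, however, uses Toponogov's theorem and Perelman's DC-calculus, and both require a sectional curvature bound.

Under a Ricci bound, one can exponentiate the gradient of a Kantorovich potential \cite{GRS} and differentiate functions twice along the resulting geodesics \cite{GT}. One can also integrate Sobolev vector fields \cite{AT} and, in the non-collapsed case, transport vectors along their flows \cite{CGP}. These results treat one vector field at a time, that is, a negligible subset of phase space. To our knowledge, it was not known whether a geodesic between two generic points is determined by its initial velocity, or whether a boundaryless non-collapsed Ricci limit space must contain an infinite local geodesic.

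We answer the question above by reversing the classical argument: the exponential map and its differential are constructed from the ABP estimate.

\medskip

Let $(X,\dist,\mm)$ be an $\RCD(K,N)$ space of essential dimension $n$. Up to a null set, $X$ is covered by Borel charts $(U,h)$, and $\mm=\theta\vol$, where $\vol$ is the restriction of $\Hd^n$ to the charts. Each point of a chart has a Euclidean tangent space $T_xX$. These notions are recalled in Subsection \ref{ss:charts}.

\begin{definition}[Liouville measure and logarithm]
The \emph{Liouville measure} $\Lv$ on $TX$ is the product of $\vol$ with the Lebesgue measures of the spaces $T_xX$. The \emph{logarithm} is defined for $\mm\otimes\mm$-a.e.\ $(x,y)$ by
\[
\log(x,y)=\log_xy:=-\tfrac12\nabla_x\dist^2(x,y)\in T_xX .
\]
A map is \emph{countably Lipschitz} if its domain is, up to a null set, a countable union of Borel sets on which it is Lipschitz when read in charts.
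\end{definition}

Countably Lipschitz maps are approximately differentiable almost everywhere. Below, a \emph{geodesic} is minimizing and has constant speed, and a \emph{local geodesic} is a curve which is a geodesic near each time.

\begin{theorem}[Geodesic flow]\label{th:flow}
Let $(X,\dist,\mm)$ be an $\RCD(K,N)$ space with $K\in\R$ and $N\in(1,\infty)$. To $\Lv$-a.e.\ $v\in TX$ one can assign measurably a local geodesic $\gamma_v:I_v\to X$, defined on a maximal open interval $I_v\ni0$ and with velocity $v$ at time $0$, so that $\gamma_{\lambda v}(t)=\gamma_v(\lambda t)$ for $\lambda\ne0$ and the following hold.
\begin{itemize}
\item[(i)] For $\mm\otimes\mm$-a.e.\ $(x,y)$, the restriction of $\gamma_{\log_xy}$ to $[0,1]$ is the unique geodesic from $x$ to $y$. This property determines $\gamma_v$ for $\Lv$-a.e.\ $v$.
\item[(ii)] Up to null sets, $\log$ is a bijection from $X\times X$ onto
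\[
\mathcal S:=\{v:\gamma_v\text{ is minimizing on }[0,s]\text{ for some }s>1\}.
\]
Both $\log$ and its inverse are countably Lipschitz. The Jacobian $J(x,y)$ of $\log$, with respect to $\vol\otimes\vol$ and $\Lv$, is positive and symmetric.
\item[(iii)] Fix $t\in\R$. For a.e.\ $v\in D_t:=\{v:t\in I_v\}$, the curve $\gamma_v$ has a velocity $\Phi_t(v)\in TX$ at time $t$, and $\gamma_{\Phi_t(v)}=\gamma_v(t+\cdot)$. Up to null sets, $\Phi_t:D_t\to D_{-t}$ is a bijection which preserves $\Lv$. It is countably Lipschitz, and its approximate differential is symplectic.
\end{itemize}
\end{theorem}

The space is \emph{non-collapsed} if $\mm=\Hd^N$; then $n=N$ and $\theta=1$ \cite{DPG}. Such a space is \emph{without boundary} if no tangent cone is a half-space. Let $s_\kappa$ solve $s''+\kappa s=0$ with $s(0)=0$ and $s'(0)=1$, and put $\kappa=K/(N-1)$.

\begin{theorem}[Completeness]\label{th:complete}
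Let $X$ be a non-collapsed $\RCD(K,N)$ space. Then Bishop's inequality holds in the form
\begin{equation}\label{eq:bishop}
J(x,y)\ge\Big(\frac{\dist(x,y)}{s_\kappa(\dist(x,y))}\Big)^{N-1}\qquad\text{for a.e.\ }(x,y).
\end{equation}
If $X$ is without boundary, then $I_v=\R$ for $\Lv$-a.e.\ $v$. Thus $(\Phi_t)_{t\in\R}$ is a one-parameter group of measure-preserving transformations of $(TX,\Lv)$.
\end{theorem}

For such a space, let $\Lambda_X$ be the image of $\Lv|_{\{|v|\le1\}}$ under $v\mapsto\gamma_v\in C(\R,X)$. The next result shows that, on a Ricci limit space, our flow is the limit of the smooth ones.

\begin{theorem}[Stability]\label{th:stab}
Let $X_i$ be compact non-collapsed $\RCD(K,N)$ spaces without boundary, with $\inf_i\Hd^N(X_i)>0$. Suppose that they converge to $X$ in the Hausdorff distance inside a compact metric space $Z$. Then $\Lambda_{X_i}\to\Lambda_X$ weakly as measures on $C(\R,Z)$.
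\end{theorem}

The differentiability statements rest on the following theorem. It applies in particular to squared distance functions and to Kantorovich potentials.

\begin{theorem}[Second differentiability]\label{th:alex}
Let $f$ be a locally Lipschitz function on an $\RCD(K,N)$ space whose Laplacian is locally bounded from above, and let $(U,h)$ be a chart. For a.e.\ $x\in U$ there is a symmetric matrix $Q$ such that, with $\xi=h(x')-h(x)$,
\begin{equation}\label{eq:taylor}
f(x')\ge f(x)+\dd f(x)\cdot\xi+\tfrac12Q(\xi,\xi)+o(\dist^2(x,x'))\qquad\text{as }x'\to x,
\end{equation}
with equality when $x'$ ranges in a set of density one at $x$. Moreover $\dd f$ is countably Lipschitz, with approximate differential $Q$.
\end{theorem}

For Alexandrov spaces, see \cite{AB} for the second-order calculus of DC functions. A weak second-order structure on Ricci limit spaces was found by Honda \cite{Hon}.

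\begin{example}[Role of the hypotheses]
Theorem \ref{th:complete} covers non-collapsed limits of complete manifolds with Ricci curvature bounded below, and Alexandrov spaces without boundary. Completeness fails on a Euclidean half-space. It also fails on $[0,\pi]$ with the measure $\sin^{N-1}r\,\dd r$, which is a collapsed limit of closed manifolds when $N$ is an integer. The last example also shows that the invariant measure must be built from $\vol$ and not from $\mm$.
\end{example}

\noindent{\bf Final remarks:}
\begin{itemize}
\item The geodesic $\gamma_v$ is defined by sliding paraboloids under a coordinate function with gradient $v$. The main point is that almost every geodesic between two points arises in this way. We prove this by applying the ABP estimate to a perturbed distance function, which shows that $\dist^2(\cdot,z)$ is strictly convex at $x$ for suitable $z$ close to $x$ on the geodesic (Lemma \ref{lem:convex}).
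\item The differential of $\Phi_t$ takes the place of Jacobi fields. It solves the linearized initial value problem, conserves the Wronskian, and satisfies \eqref{eq:bishop} in the non-collapsed case. We do not derive a second-order equation involving a curvature tensor.
\item Uniqueness is meant as in the theory of regular Lagrangian flows. By (i) and Lemma \ref{lem:vel}, a family of geodesics with prescribed velocities agrees a.e.\ with $(\gamma_v)$ provided its pairs of endpoints do not concentrate on a null set. We do not exclude further geodesics with the same velocity and exceptional endpoints.
\end{itemize}

\noindent{\bf Organization of the paper:}
Section \ref{s:pre} states the known results that we use. Section \ref{s:main} contains the proofs and two applications.

\section{Preliminaries}\label{s:pre}

Throughout, $\mm$ has full support and $X$ is not a point. We write $c(x,y)=\frac12\dist^2(x,y)$ and $c_y=c(\cdot,y)$. For $s,t>0$,
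\begin{equation}\label{eq:tri}
\frac{c(x,z)}{s+t}\le\frac{c(x,y)}s+\frac{c(y,z)}t,
\end{equation}
with equality if and only if $y$ divides a geodesic from $x$ to $z$ in the ratio $s:t$. The sets to which we apply Fubini's theorem are Borel or analytic, hence measurable.

\subsection{Curvature-dimension condition and the ABP estimate}

We write $\Delta f\le A$ if $-\int\langle\nabla f,\nabla\varphi\rangle\,\dd\mm\le A\int\varphi\,\dd\mm$ for all compactly supported Lipschitz $\varphi\ge0$. For $A\ge0$, this bound is preserved by infima of locally equi-Lipschitz families and by truncation from above. We use the following facts about $\RCD(K,N)$ spaces.

\begin{itemize}
\item[(P1)] $X$ is proper, geodesic and locally doubling. Spheres are negligible, and a local $(1,1)$-Poincar\'e inequality holds \cite{St,Raj}. We have $\Delta c_y\le C(K,N,R)$ on $B_R(y)$ \cite{G15}. The product $X\times X$ is $\RCD(K,2N)$, and its Dirichlet form is the sum of the two partial ones \cite{AGS,EKS}.
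\item[(P2)] Geodesics do not branch \cite{Deng}. Hence two local geodesics which agree on a non-trivial interval agree on their common domain.
\item[(P3)] If $f\ge0$ is bounded and Lipschitz, $\Delta f\le A$ on $X$ and $f(x)=0$, then $\fint_{B_r(x)}f\,\dd\mm\le C(K,N)Ar^2$ for $r\le1$. Indeed, the heat flow satisfies $P_{r^2}f(x)\le Ar^2$, and the heat kernel has a Gaussian lower bound \cite{JLZ}. This mean value inequality goes back to \cite{CN}.
\item[(P4)] Let $f\in W^{1,2}(B)$ have bounded Laplacian on an open set $B$. Then $f$ is locally Lipschitz, and for $r\le1$ and $B_{\lambda r}(x)\subset B$,
\[
\Lip(f|_{B_r(x)})\le C\Big(\frac1r\fint_{B_{\lambda r}(x)}|f|\,\dd\mm+r\|\Delta f\|_\infty\Big),
\]
where $C,\lambda$ depend only on $K,N$. This is \cite{Jiang} combined with Moser's local bound. Moreover $\Hess f\in L^2_{\rm loc}$ depends linearly on $f$, and $|\nabla f|\in W^{1,2}_{\rm loc}$ with $|\nabla|\nabla f||\le|\Hess f|$ \cite{Sav,G18}.
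\item[(P5)] Let $b\le f$ be Lipschitz on a ball $B$, with $\Delta b\ge-A$ and $\Delta f\le A$, where $A\ge0$. Then there is $\eta\in W^{1,2}(B)$ with $b\le\eta\le f$ and $|\Delta\eta|\le A$. This is the Lewy--Stampacchia inequality for the double obstacle problem \cite{GM}.
\end{itemize}

The following dimension-free form of the ABP estimate is enough for our purposes.

\begin{theorem}[ABP estimate, \cite{G23}]\label{th:abp}
Let $f$ be bounded and Lipschitz, with $\Delta f\le A$ on $X$ for some $A>0$, and let $t>0$. For $\mm$-a.e.\ $z$, the function $f+c_z/t$ has a unique minimizer $F_t(z)$, and
\[
(F_t)_\sharp\mm\le\exp\big(t(A+2K^-\operatorname{osc}f)\big)\,\mm .
\]
\end{theorem}

For the completeness of the flow we need one more result. Here $\omega_N$ is the volume of the Euclidean unit ball.

\begin{theorem}[Vanishing of the metric-measure boundary, \cite{BMS}]\label{th:bms}
If $X$ is non-collapsed and without boundary, then for every bounded Borel set $B$,
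\[
\int_B\Big|1-\frac{\mm(B_s(x))}{\omega_Ns^N}\Big|\,\dd\mm(x)=o(s)\qquad\text{as }s\downarrow0 .
\]
\end{theorem}

\subsection{Charts and the tangent bundle}\label{ss:charts}

By \cite{MN,BS,BPS}, almost all of $X$ is covered by countably many disjoint bounded Borel sets $U$ with the following property. There is a bounded Lipschitz map $h:X\to\R^n$ with bounded Laplacian such that $h|_U$ is bi-Lipschitz, and $\mm|_U=\theta\Hd^n|_U$ with $0<\theta<\infty$. One takes for $h$ a harmonic splitting map multiplied by a cut-off function with bounded Laplacian. We call $(U,h)$ a \emph{chart}, and put $\theta=\infty$ outside the charts.

We apply the metric differentiability theorem \cite{Kir} and the Lebesgue density theorem, and remove a null set from $U$. Then each $x\in U$ carries a scalar product $g_x$ on $\R^n$ such that, as $r\downarrow0$:
\begin{itemize}
\item[(C1)] $\dist(x',x'')=|h(x')-h(x'')|_{g_x}+o(r)$, uniformly for $x',x''\in B_r(x)$;
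\item[(C2)] the image of $r^{-n}\mm|_{B_r(x)}$ under $(h-h(x))/r$ converges weakly to $\theta(x)\vol_{g_x}$ restricted to the unit ball of $g_x$.
\end{itemize}
The $g_x$ are uniformly equivalent to the standard scalar product on each $U$, and $h$ maps $\vol|_U$ to $\sqrt{\det g}\,\dd\xi$ on $h(U)$.

A function $f$ is \emph{differentiable} at $x\in U$ if
\[
f(x')=f(x)+\dd f(x)\cdot(h(x')-h(x))+o(\dist(x,x')).
\]
Locally Lipschitz functions are differentiable a.e., and $|\nabla f|$ is the dual $g_x$-norm of $\dd f(x)$ \cite{Che}. Products of charts have all these properties on $X\times X$.

We identify vectors with covectors by means of $g_x$. Thus $TX$ is the disjoint union of the sets $U\times\R^n$, where $(x,a)$ stands for the gradient of $a\cdot h$ at $x$, and $|a|$ is its length. A curve $\gamma$ with $\gamma_0=x$ has \emph{velocity} $a$ if $(h\circ\gamma)'(0)=g_x^{-1}a$. In the coordinates $(\xi,a)=(h(x),a)$, the symplectic form is $\sum_i\dd a_i\wedge\dd\xi_i$ and $\Lv=\dd\xi\,\dd a$.

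The area formula applies to countably Lipschitz maps. If such a map has non-zero Jacobian a.e., then its domain is, up to a null set, a countable union of Borel sets on which it is bi-Lipschitz.

\section{The geodesic flow}\label{s:main}

\subsection{Contact sets}

We say that $z$ is a \emph{$t$-vertex} of $x$ for $f$ if $x$ minimizes $f+c_z/t$ over $X$. The \emph{contact set} $\Rem_t(f)$ consists of the points which have a $t$-vertex. If $\gamma:[0,t]\to X$ is a geodesic from $x$ to $z$ and $0<s<t$, then \eqref{eq:tri} gives
\begin{equation}\label{eq:slide}
\frac{c_{\gamma_s}}s-\frac{c_z}t\quad\text{is minimal at }x .
\end{equation}
So if $z$ is a $t$-vertex of $x$, then $\gamma_s$ is an $s$-vertex of $x$.

\begin{lemma}\label{lem:full}
Let $f$ be as in Theorem \ref{th:abp}. The sets $\Rem_t(f)$ are closed and increase as $t\downarrow0$, and their union has full measure.
\end{lemma}

\begin{proof}
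A $t$-vertex of $x$ lies within distance $2Lt$ of $x$, where $L=\Lip f$. So $\Rem_t(f)$ is closed, and monotonicity follows from \eqref{eq:slide}. By Theorem \ref{th:abp},
\[
\mm(B_R(o))\le e^{Ct}\,\mm\big(\Rem_t(f)\cap B_{R+2Lt}(o)\big)
\]
for every ball $B_R(o)$. Now let $t\downarrow0$.
\end{proof}

\begin{lemma}\label{lem:vel}
Let $f$ be differentiable at $x\in U$, and let $z$ be a $t$-vertex of $x$ for $f$. Then every geodesic $\gamma:[0,t]\to X$ from $x$ to $z$ has initial velocity $\dd f(x)$. In particular, if $c_y$ is differentiable at $x$, then every geodesic $[0,1]\to X$ from $x$ to $y$ has initial velocity $\log_xy$.
\end{lemma}

\begin{proof}
Put $a=\dd f(x)$ and $\ell=\dist(x,z)/t$. The slope of $c_z/t$ at $x$ is at most $\ell$, so minimality and (C2) give $|a|\le\ell$. Let $\xi_s=h(\gamma_s)-h(x)$. Minimality along $\gamma$ gives $a\cdot\xi_s\ge\ell^2s+o(s)$, while $|\xi_s|_{g_x}=\ell s+o(s)$ by (C1). The equality case of the Cauchy--Schwarz inequality yields $\xi_s/s\to g_x^{-1}a$. For the last assertion, take $f=-c_y$, $z=y$ and $t=1$.
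\end{proof}

The next lemma is a form of the absolute continuity of displacement interpolations, cf.\ \cite{GRS}.

\begin{lemma}\label{lem:null}
Let $\Gamma$ be a set of geodesics $[0,1]\to X$. Assume that there are real functions $\varphi_0,\varphi_1$ such that $\varphi_1(\sigma_1)-\varphi_0(\gamma_0)\le c(\gamma_0,\sigma_1)$ for all $\gamma,\sigma\in\Gamma$, with equality if $\sigma=\gamma$. Let $s\in[0,1]$, $t\in(0,1)$ and $\mm(E)=0$. Then the set $\{\gamma_s:\gamma\in\Gamma,\ \gamma_t\in E\}$ is negligible.
\end{lemma}

\begin{proof}
Reversing time if necessary, we may assume $s<t$. By a countable decomposition, we may assume that $\Gamma$ is bounded and that $\varphi_1$ is bounded on its endpoints. Put
\[
f=\inf_{\sigma\in\Gamma}\Big(\frac{c_{\sigma_1}}{1-t}-\varphi_1(\sigma_1)\Big).
\]
For $\gamma,\sigma\in\Gamma$ and $z\in X$, \eqref{eq:tri} gives
\[
\frac{c(\gamma_s,z)}{t-s}+\frac{c(z,\sigma_1)}{1-t}-\varphi_1(\sigma_1)\ge-s\,c(\gamma_0,\gamma_1)-\varphi_0(\gamma_0),
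\]
with equality for $\sigma=\gamma$ and $z=\gamma_t$. So $\gamma_t$ minimizes $f+c_{\gamma_s}/(t-s)$. This remains true after truncating $f$ from above at a high level. The truncated function satisfies the hypotheses of Theorem \ref{th:abp}, which gives the claim.
\end{proof}

We will apply Lemma \ref{lem:null} to two families. The first consists of all geodesics issuing from a point $x$, with $\varphi_0=0$ and $\varphi_1=c_x$. The second consists of the geodesics from points of $\Rem_T(f)$ to their $T$-vertices, with $\varphi_0=Tf$ and $\varphi_1(z)=\min_X(Tf+c_z)$.

\subsection{Second differentiability}

\begin{lemma}\label{lem:bdd}
Let $\eta$ have bounded Laplacian on a ball $B$. Then for a.e.\ $x\in U\cap B$ the expansion \eqref{eq:taylor} holds for $\eta$, with equality for all $x'$. Moreover $\dd\eta$ is countably Lipschitz, with approximate differential $Q$.
\end{lemma}

\begin{proof}
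For $a\in\R^n$, put $w_a=|\nabla(\eta-a\cdot h)|$. By (P4), $|\nabla w_a|\le C_aH$, where $H=|\Hess\eta|+|\Hess h|\in L^2_{\rm loc}$ and $C_a$ is locally bounded in $a$. Almost every $x\in U\cap B$ is a Lebesgue point of $H$ and of $w_a$ for all rational $a$, with $w_a(x)=|\dd\eta(x)-a|$. Summing the Poincar\'e inequality over dyadic balls, we get for small $r$
\[
\fint_{B_r(x)}w_a\,\dd\mm\le|\dd\eta(x)-a|+C_aC_xr .
\]
Let $a\to\dd\eta(x)$, and put $\eta_x=\eta-\eta(x)-\dd\eta(x)\cdot(h-h(x))$. Then $\fint_{B_r(x)}|\nabla\eta_x|\le C_xr$. A second dyadic summation gives $\fint_{B_r(x)}|\eta_x|\le C_xr^2$. By (P4),
\begin{equation}\label{eq:lipr}
\Lip(\eta_x|_{B_r(x)})\le C_xr\qquad\text{for }r\le r_x .
\end{equation}

Cover almost all of $U\cap B$ by countably many Borel sets $W$ on which $C_x$ is bounded and $r_x>2\operatorname{diam}W$. For $x,x'\in W$, \eqref{eq:lipr} gives
\[
|\eta_x(x')|\le C|h(x')-h(x)|^2,\qquad|\dd\eta(x')-\d\eta(x)|\le C|h(x')-h(x)| .
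\]
By Whitney's extension theorem \cite[Chapter VI]{Stein}, there is $\tilde\eta\in C^{1,1}(\R^n)$ with $\eta=\tilde\eta\circ h$ and $\dd\eta=D\tilde\eta\circ h$ on $W$.

Let $x$ be a density point of $W$ such that $\tilde\eta$ is twice differentiable at $h(x)$, with Hessian $Q$. The expansion then holds for $x'\in W$. By doubling, any other point $x'$ lies within distance $o(\dist(x,x'))$ of $W$. So \eqref{eq:lipr} extends the expansion to $x'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:alex}]
The statement is local. Outside a given ball $B_R(o)$ we may add a large multiple of $(c_o-R^2/2)_+^2$ to $f$, truncate from above, and extend by a constant. Thus we may assume that $f$ satisfies the hypotheses of Theorem \ref{th:abp}.

We now use the regularization idea of Gigli--Mosconi \cite{GM}. Put
\[
b_t=\sup_{z\in X}\Big(\min_X\big(f+c_z/t\big)-c_z/t\Big).
\]
Then $b_t\le f$, with equality on $\Rem_t(f)$. Near any point, only vertices at bounded distance contribute to the supremum, so $\Delta b_t\ge-C/t$. By (P5), there is a function $\eta$ with bounded Laplacian on $B_R(o)$ such that
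\begin{equation}\label{eq:sandwich}
\eta\le f\ \text{ on }B_R(o),\qquad\eta=f\ \text{ on }\Rem_t(f)\cap B_R(o).
\end{equation}
Lemma \ref{lem:bdd} proves the theorem at almost every density point of $\Rem_t(f)\cap B_R(o)$. We conclude by Lemma \ref{lem:full}.
\end{proof}

By (P1), Theorem \ref{th:alex} applies to $c$ on $X\times X$. In a product chart with coordinates $(\xi,\zeta)$, we write its matrix as
\begin{equation}\label{eq:block}
\begin{pmatrix}A&-M\\-M^{T}&B\end{pmatrix}.
\end{equation}
In particular, $\log$ is countably Lipschitz. In charts it is the map $(\xi,\zeta)\mapsto(\xi,-\partial_\xi c)$, whose Jacobian determinant is $\det M$.

\begin{definition}[Regular pairs]
A pair $(x,y)$ of distinct points, both lying in charts, is \emph{regular} if the following conditions hold for it and for $(y,x)$.
\begin{itemize}
\item[(R1)] There are $p\in X$ and $\delta>0$ such that $x$ minimizes $c_y+c_p/\delta$.
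\item[(R2)] The function $c_y$ is differentiable at $x$ and satisfies \eqref{eq:taylor} with $Q=A(x,y)$, with equality on a set of density one at $x$.
\end{itemize}
\end{definition}

Almost every pair is regular. For (R1), apply Lemma \ref{lem:full} to truncations of $c_y$. For (R2), restrict \eqref{eq:sandwich} and the expansion of $\eta$ from $X\times X$ to $X\times\{y\}$. By Fubini's theorem, almost every point of a contact set is a density point of its slice, and (R2) follows.

By (R1), \eqref{eq:tri} and (P2), a regular pair is joined by a unique geodesic $\gamma^{xy}:[0,1]\to X$, and this geodesic extends beyond either endpoint. Lemma \ref{lem:null} and Fubini's theorem show that, for each $t\in(0,1)$,
\begin{equation}\label{eq:nonsing}
\text{null sets have null preimages under }(x,y)\mapsto(x,\gamma^{xy}_t).
\end{equation}
If $(x,\gamma^{xy}_t)$ is regular too, then $\log_x\gamma^{xy}_t=t\log_xy$ by Lemma \ref{lem:vel}.

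\subsection{The exponential map}

\subsubsection*{Construction of the geodesics}

Let $v=(x,a)\in TX$, with $x$ in the chart $(U,h)$. A \emph{$t$-vertex of $v$} is a $t$-vertex of $x$ for the function $u_a:=a\cdot h$. Let $\mathcal C_t$ be the set of vectors which have a $t$-vertex, and put
\[
\mathcal D=\Big\{v\ne0:\ v\text{ and }-v\text{ belong to }\textstyle\bigcup_{t>0}\mathcal C_t\Big\}.
\]
By Lemma \ref{lem:full} and Fubini's theorem, $\mathcal D$ has full $\Lv$-measure.

Let $v\in\mathcal D$. Take an $s$-vertex $p$ of $-v$ and a $t$-vertex $z$ of $v$. Adding the two minimality properties, we see that $x$ minimizes $c_p/s+c_z/t$. So any geodesics from $p$ to $x$ and from $x$ to $z$ join to form a geodesic $[-s,t]\to X$, which has velocity $v$ at time $0$ by Lemma \ref{lem:vel}. By (P2), the vertices and these geodesics are unique.

\emph{We define $\gamma_v$ as the maximal extension of this curve to a local geodesic on an open interval.} The construction gives $\gamma_{\lambda v}(t)=\gamma_v(\lambda t)$ for all $\lambda\ne0$. By uniqueness, the maps $v\mapsto\gamma_v(t)$ are measurable.

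\subsubsection*{Almost every geodesic is obtained in this way}

\begin{lemma}[Strict convexity at short distance]\label{lem:convex}
For a.e.\ $(x,y)$, there are infinitely many $t\in\{\frac12,\frac13,\dots\}$ such that $(x,\gamma^{xy}_t)$ is regular and $A(x,\gamma^{xy}_t)$ is positive definite.
\end{lemma}

\begin{proof}
By \eqref{eq:nonsing}, we may assume that $(x,y)$ and all the pairs $(x,\gamma^{xy}_t)$ with $t=\frac12,\frac13,\dots$ are regular. In Steps 1 and 2, constants may depend on $(x,y)$ but not on $t$. Put $z=\gamma^{xy}_t$ and
\[
e=\frac{c_z}t+\frac{c(z,y)}{1-t}-c_y,\qquad E=\frac{A(x,z)}t-A(x,y).
\]
By \eqref{eq:tri}, $e\ge0$ and $e(x)=0$. By (R2),
\begin{equation}\label{eq:exc}
e(x')=\tfrac12E(\xi,\xi)+o(\dist^2(x,x'))\quad\text{on a set of density one at }x.
\end{equation}
In particular $E\ge0$. We bound the trace of $E$ from above and its determinant from below.

\medskip
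{\bf Step 1.} Trace.

Take $p,\delta$ as in (R1). By \eqref{eq:tri},
\[
e\le\tilde e:=\frac{c_z}t+\frac{c_p}\delta-\frac{c(p,z)}{t+\delta},\qquad\tilde e(x)=0 .
\]
The set $\{\tilde e\le2\}$ is bounded independently of $t$, so $\Delta\min(\tilde e,1)\le C/t$ on $X$. By (P3), $\fint_{B_r(x)}e\le Cr^2/t$ for small $r$. With \eqref{eq:exc} and (C2), this gives
\begin{equation}\label{eq:trace}
\operatorname{tr}_{g_x}(tE)\le C .
\end{equation}

\medskip
{\bf Step 2.} Determinant.

Fix $L>\sup_{B_1(x)}c_y$. For $0<\rho\le1$, put
\[
f_\rho=\min\Big\{\frac{c_y}{1-t}+\frac1t\min\Big(c_z-\frac{\rho^2}2,\,0\Big),\ L\Big\}.
\]
Then $\Delta f_\rho\le C/t$ and $\operatorname{osc}f_\rho\le C/t$. Let $x'\in B_1(x)$ satisfy $e(x')<\rho^2/(2t)$. Outside $B_\rho(z)$ we have $f_\rho+c_{x'}/t\ge c(x',y)$ by \eqref{eq:tri}, whereas
\[
f_\rho(z)+\frac{c(x',z)}t\le c(x',y)+e(x')-\frac{\rho^2}{2t}<c(x',y).
\]
So every minimizer of $f_\rho+c_{x'}/t$ lies in $B_\rho(z)$. Theorem \ref{th:abp} yields
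\[
\mm\big(\{e<\rho^2/(2t)\}\cap B_1(x)\big)\le C\,\mm(B_\rho(z)).
\]
Divide by $\rho^n$ and let $\rho\downarrow0$. On the left, use \eqref{eq:exc} and (C2) on the balls $B_{R\rho}(x)$, with $R$ arbitrarily large. We obtain
\[
\theta(x)\vol_{g_x}\{\xi:tE(\xi,\xi)<1\}\le C\,\theta(z).
\]
Hence $\det_{g_x}(tE)\ge C^{-1}\theta(z)^{-2}$. Together with \eqref{eq:trace}, this gives
\begin{equation}\label{eq:lower}
\frac{A(x,z)}t\ge A(x,y)+\frac{g_x}{C\,t\,\theta(z)^2}.
\end{equation}

\medskip
{\bf Step 3.} The density along the geodesic.

Fix $y$ and $R$. For $x\in B_R(y)$, the point $\gamma_t^{xy}\in B_R(y)$ minimizes $\min\{c_y/(1-t),R^2\}+c_x/t$. By Theorem \ref{th:abp}, for $t\le\frac12$ and $\lambda>0$,
\[
\mm\{x\in B_R(y):\theta(\gamma^{xy}_t)>\lambda\}\le C(K,N,R)\,\mm\big(\{\theta>\lambda\}\cap B_R(y)\big).
\]
The right-hand side tends to $0$ as $\lambda\to\infty$. By Fatou's lemma, $\liminf_k\theta(\gamma^{xy}_{1/k})<\infty$ for a.e.\ $(x,y)$. The claim now follows from \eqref{eq:lower}.
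\end{proof}

\begin{proposition}\label{pr:inj}
The preimage under $\log$ of an $\Lv$-null set is null. For a.e.\ $(x,y)$, the vector $v=\log_xy$ belongs to $\mathcal D$, and $\gamma_v=\gamma^{xy}$ on $[0,1]$.
\end{proposition}

\begin{proof}
{\bf Step 1.} For a.e.\ $(x,y)$ and all small $s$, the point $\gamma_s^{xy}$ is an $s$-vertex of $\log_xy$.

Write $\gamma=\gamma^{xy}$ and $\log_xy=(x,a)$, and take $t$ as in Lemma \ref{lem:convex}. The function $u_a+c_{\gamma_t}/t$ has zero differential at $x$, and $u_a$ is linear in the chart. By (R2) and (C1), $x$ minimizes this function on some ball $B_\rho(x)$. By \eqref{eq:slide}, $x$ minimizes $u_a+c_{\gamma_s}/s$ on the same ball for every $s<t$. As $s\downarrow0$, this last function tends to $+\infty$ uniformly outside the ball and stays bounded at $x$. So the minimum is global for small $s$.

\medskip
{\bf Step 2.} Null sets.

Let $\mathcal N\subset TX$ be a Borel null set. Fix a chart $U$ and $t\in\{\frac12,\frac13,\dots\}$. Let $G$ be the set of regular pairs $(x,z)$ with $x\in U$ and $A(x,z)>0$ such that
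\[
(x,a):=t^{-1}\log_xz\ \text{ belongs to }\mathcal N\text{ and has the $t$-vertex }z .
\]
For a.e.\ $a\in\R^n$, the slice $\mathcal N_a=\{x\in U:(x,a)\in\mathcal N\}$ is null. For such $a$, Theorem \ref{th:abp} shows that the points $z$ for which $u_a+c_z/t$ has a minimizer in $\mathcal N_a$ form a null set. Hence the image of $G$ under $(x,z)\mapsto(a,z)$ is null in $\R^n\times X$.

This map is countably Lipschitz, and its Jacobian determinant in charts is $\det(-A/t)\ne0$. By the area formula, $G$ is null. By Lemma \ref{lem:convex} and Step 1, for a.e.\ $(x,y)\in\log^{-1}(\mathcal N)$ the pair $(x,\gamma^{xy}_t)$ lies in $G$ for some choice of $U$ and $t$. So $\log^{-1}(\mathcal N)$ is null by \eqref{eq:nonsing}.

\medskip
{\bf Step 3.} Conclusion.

By Step 2, $v=\log_xy\in\mathcal D$ for a.e.\ $(x,y)$. By Step 1, $\gamma_v$ and $\gamma^{xy}$ agree for small positive times. By (P2), they agree on $[0,1]$.
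\end{proof}

\subsubsection*{Almost every vector leads to a generic pair}

\begin{proposition}\label{pr:surj}
If $\mathcal N\subset X\times X$ is null, then $(\gamma_v(0),\gamma_v(1))\notin\mathcal N$ for $\Lv$-a.e.\ $v\in\mathcal S$.
\end{proposition}

\begin{proof}
{\bf Step 1.} A fixed vertex.

Fix a chart $U$, a point $z$ and $t>0$. Let $P_z$ be the set of $x\in U$ such that $z$ is a $t$-vertex of $(x,a)$ for some $a$. By Lemma \ref{lem:vel}, $a=a_z(x)$ is unique. We claim that $a_z:P_z\to\R^n$ maps null sets to null sets.

We may restrict to a part of $P_z$ on which $a_z$ is bounded. Let $x,x'$ lie in this part, with values $a,a'$, and let $r=\dist(x,x')$ be small. The function
\[
e=u_a+c_z/t-\min_X(u_a+c_z/t)
\]
is non-negative and vanishes at $x$. The analogous function $e'$ for $a'$ is non-negative and vanishes at $x'$. Applying (P3) to their truncations and using doubling, we get $\fint_{B_r(x)}(e+e')\le Cr^2$. Since $e-e'-(a-a')\cdot h$ is constant,
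\[
\inf_{\lambda\in\R}\fint_{B_r(x)}|(a-a')\cdot h-\lambda|\,\dd\mm\le Cr^2 .
\]
By (C2), the left-hand side is at least $r|a-a'|/C_x$ for $r\le r_x$. Thus $a_z$ is pointwise Lipschitz at \emph{every} point of the part considered. So this part is a countable union of sets on which $a_z$ is Lipschitz, with no exceptional set. The claim follows, because $\mm$-null subsets of $U$ are $\Hd^n$-null.

\medskip
{\bf Step 2.} Short times.

Let $\mathcal N'\subset X\times X$ be a Borel null set. By Step 1 and Fubini's theorem, the set
\[
\mathcal N''=\{(a_z(x),z):x\in P_z,\ (x,z)\in\mathcal N'\}\subset\R^n\times X
\]
is null. So its slice $\mathcal N''_a$ is null for a.e.\ $a$. For such $a$, apply Lemma \ref{lem:null} to the geodesics from $\Rem_{2t}(u_a)$ to the $2t$-vertices, at the parameters $0$ and $\frac12$. It shows that the points $x\in U$ with $(x,a)\in\mathcal D\cap\mathcal C_{2t}$ and $\gamma_{(x,a)}(t)\in\mathcal N''_a$ form a null set. Therefore
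\begin{equation}\label{eq:short}
(\gamma_v(0),\gamma_v(t))\notin\mathcal N'\qquad\text{for a.e.\ }v\in\mathcal D\cap\mathcal C_{2t}.
\end{equation}

\medskip
{\bf Step 3.} Time one.

We may assume that $\mathcal N$ is Borel. Fix rational numbers $0<t<1<s$. Consider the pairs $(\gamma_0,\gamma_t)$, where $\gamma:[0,s]\to X$ is a geodesic with $(\gamma_0,\gamma_1)\in\mathcal N$. By Lemma \ref{lem:null}, applied to the geodesics issuing from each point, and by Fubini's theorem, these pairs lie in a null set $\mathcal N'$. Every $v\in\mathcal S$ belongs to some $\mathcal C_{2t}$, and $\gamma_v$ is minimizing on some $[0,s]$. So \eqref{eq:short} proves the proposition.
\end{proof}

\subsection{Main results}

\subsubsection*{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{th:flow}]
{\bf Step 1.} The logarithm.

If $\det M=0$ on a set of positive measure, then by the area formula $\log$ maps some set of positive measure to a null set. This contradicts Proposition \ref{pr:inj}. Hence, in view of \eqref{eq:block},
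\[
J(x,y)=\frac{|\det M(x,y)|}{\sqrt{\det g_x\det g_y}}
\]
is positive and symmetric almost everywhere.

Choose a symmetric Borel set $\mathcal Z$ of regular pairs, of full measure, on which the last conclusion of Proposition \ref{pr:inj} holds. We may assume that $\mathcal Z$ is a countable union of sets on which $\log$ is bi-Lipschitz. On $\mathcal Z$ we have $y=\gamma_{\log_xy}(1)$, so $\log$ is injective there. By (R1), $\log(\mathcal Z)\subset\mathcal S$.

Conversely, Proposition \ref{pr:surj} gives $(\gamma_v(0),\gamma_v(1))\in\mathcal Z$ for a.e.\ $v\in\mathcal S$. By Lemma \ref{lem:vel}, the logarithm of this pair is $v$. This proves (ii) and the first assertion of (i). Every $v\in\mathcal D$ satisfies $v/k\in\mathcal S$ for large $k$, so the uniqueness assertion of (i) follows by homogeneity.

\medskip
{\bf Step 2.} Minimizing segments.

Fix $s>0$. Almost every $v\in s^{-1}\mathcal S$ has the form $v=s^{-1}\log_xy$ with $(x,y)\in\mathcal Z$. Put $w=-s^{-1}\log_yx$. Since $(y,x)\in\mathcal Z$, we have $w\in\mathcal D$ and $\gamma_w(\tau)=\gamma_v(s+\tau)$ for $-s\le\tau\le0$. By (P2), $\gamma_w=\gamma_v(s+\cdot)$, and in particular $\Phi_s(v)=w$.

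In charts, $v=(\xi,a)$ and $w=(\zeta,b)$, where
\[
a=-s^{-1}\partial_\xi c,\qquad b=s^{-1}\partial_\zeta c .
\]
The maps $(\xi,\zeta)\mapsto v$ and $(\xi,\zeta)\mapsto w$ are injective, and bi-Lipschitz on countably many pieces. Both have Jacobian $s^{-n}|\det M|$. So $\Phi_s$ is countably Lipschitz and preserves $\Lv$ on $s^{-1}\mathcal S$. Since the matrix \eqref{eq:block} is symmetric,
\[
\sum_i\dd a_i\wedge\dd\xi_i=\frac1s\sum_{i,j}M_{ij}\,\dd\zeta_j\wedge\dd\xi_i=\sum_j\dd b_j\wedge\dd\zeta_j .
\]
Thus the approximate differential of $\Phi_s$ is symplectic.

\medskip
{\bf Step 3.} Arbitrary times.

Let $t>0$. For $k\in\mathbb N$ and $s=t/k$, let $D_{t,k}$ be the set of $v$ such that $\gamma_v$ is defined and minimizing on each interval $[js,(j+2)s]$ with $0\le j<k$. These sets cover $D_t$.

Since $\Phi_s$ preserves $\Lv$ on $s^{-1}\mathcal S$, the exceptional set of Step 2 has null preimages. So Step 2 can be applied $k$ times in succession, and $\Phi_t=(\Phi_s)^k$ a.e.\ on $D_{t,k}$. Hence $\gamma_{\Phi_t(v)}=\gamma_v(t+\cdot)$ a.e.\ on $D_t$. On each $D_{t,k}$, the map $\Phi_t$ is measure-preserving, countably Lipschitz and symplectic.

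For negative times, we use $\Phi_{-t}(v)=-\Phi_t(-v)$. The shift identity shows that $\Phi_t$ and $\Phi_{-t}$ are inverse to each other up to null sets. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:complete}]
{\bf Step 1.} The logarithm near the diagonal.

Fix $x_0\in U$, put $g=g_{x_0}$, and let $R\ge1$. For $y\in B_{Rr}(x_0)$, put $f_y=c_y-\frac12|h-h(y)|_g^2$. On $B_{2r}(x_0)$ we have $\Delta f_y\le C$. By (C1), we also have $|f_y|\le\varepsilon_rr^2$ there, where $\varepsilon_r\to0$ as $r\downarrow0$, uniformly in $y$.

Test the inequality $\Delta f_y\le C$ with $\chi^2(\varepsilon_rr^2-f_y)$, where $\chi$ is a Lipschitz cut-off between $B_r(x_0)$ and $B_{2r}(x_0)$. This gives
\[
\fint_{B_r(x_0)}|\nabla f_y|^2\,\dd\mm\le C(\varepsilon_r+\varepsilon_r^2)\,r^2 .
\]
Write $U_r=U\cap B_r(x_0)$. We have shown that $\log_xy=g(h(y)-h(x))+o(r)$ for all but a vanishing fraction of the pairs in $U_r\times B_{Rr}(x_0)$.

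Let $V\subset\R^N$ be a closed cube. If $R$ is large, then $x\in U_r$ and $\log_xy\in rV$ imply $y\in B_{Rr}(x_0)$. Hence, by (C2),
\begin{equation}\label{eq:blow}
\limsup_{r\downarrow0}\frac{(\mm\otimes\mm)\{(x,y):x\in U_r,\ \log_xy\in rV\}}{r^N\,\mm(B_r(x_0))}\le\frac{|V|}{\sqrt{\det g}}.
\end{equation}

\medskip
{\bf Step 2.} Bishop's inequality.

Let $w(x,y)$ be the right-hand side of \eqref{eq:bishop}, and write $d=\dist(x,y)$. By the measure contraction property \cite{St}, the map $y\mapsto\gamma_r^{xy}$ sends
\[
r\Big(\frac{s_\kappa(rd)}{s_\kappa(d)}\Big)^{N-1}\mm=(1+O(r^2))\,r^Nw(x,\cdot)\,\mm
\]
to a measure bounded by $\mm$. Since $\log_x\gamma_r^{xy}=r\log_xy$ a.e., the numerator in \eqref{eq:blow} is at least
\[
(1-O(r^2))\,r^N\int_{U_r}\int_{\{y:\,\log_xy\in V\}}w(x,y)\,\dd\mm(y)\,\dd\mm(x).
\]
By the Lebesgue differentiation theorem, for a.e.\ $x_0$ and all dyadic cubes $V$,
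\[
\int_{\{y:\,\log_{x_0}y\in V\}}w(x_0,y)\,\dd\mm(y)\le\frac{|V|}{\sqrt{\det g_{x_0}}}.
\]
The right-hand side is the Lebesgue measure of $V$ as a subset of $T_{x_0}X$. Thus $\log_\sharp(w\,\mm\otimes\mm)\le\Lv$. By Theorem \ref{th:flow}(ii), this means $w\le J$ almost everywhere.

\medskip
{\bf Step 3.} Completeness.

Assume that $X$ is without boundary. We follow the iteration scheme of \cite{KLP}. For a ball $B$, let $\mathcal B_s(B)$ be the set of vectors $v$ over $B$ with $|v|\le1$ and $sv\notin\mathcal S$. By \eqref{eq:bishop}, $J\ge1-Cs^2$ on $\{\dist\le s\}$ for small $s$. Using Theorem \ref{th:bms}, we get
\begin{align*}
\Lv(\mathcal B_s(B))&=\omega_N\mm(B)-s^{-N}\int_B\int_{B_s(x)}J\,\dd\mm\,\dd\mm\\
&\le\omega_N\mm(B)-(1-Cs^2)\,s^{-N}\int_B\mm(B_s(x))\,\dd\mm(x)=o(s).
\end{align*}
Fix $R,T>0$, and put $s=T/k$ and $B=B_{R+T}(o)$. Consider the vectors $v$ over $B_R(o)$ with $|v|\le1$ and $T\notin I_v$. For almost every such $v$, there is $0\le j<k$ with $v\in D_{js}$ and $\Phi_{js}(v)\in\mathcal B_s(B)$. Since the flow preserves $\Lv$, these vectors have measure at most $k\cdot o(T/k)$. Letting $k\to\infty$, we see that they form a null set. By homogeneity, $I_v=\R$ for a.e.\ $v$. The group law follows from Theorem \ref{th:flow}(iii).
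\end{proof}

\subsubsection*{Applications}

\begin{proof}[Proof of Theorem \ref{th:stab}]
The space $X$ is a non-collapsed $\RCD(K,N)$ space, and the measures $\Hd^N|_{X_i}$ converge weakly to $\mm=\Hd^N|_X$ \cite{DPG}. It is without boundary by \cite{BNS}.

The measures $\Lambda_{X_i}$ are concentrated on the compact set of $1$-Lipschitz curves, and they are invariant under time shifts. Let $\Lambda'$ be the weak limit of a subsequence. Then $\Lambda'$ is shift-invariant, is concentrated on curves in $X$, and has the same mass $\omega_N\mm(X)$ as $\Lambda_X$.

Let $\pi_s$ denote the restriction of curves to $[0,s]$. Let $\lambda^X_s$ be the image of
\[
(1-Cs^2)\,s^{-N}\,(\mm\otimes\mm)|_{\{\dist\le s\}}
\]
under the map sending a pair to its geodesic, parametrized on $[0,s]$. By Theorem \ref{th:flow}(ii) and \eqref{eq:bishop}, we can choose $C=C(K,N)$ so that, for small $s$,
\[
(\pi_s)_\sharp\Lambda_X\ge\lambda_s^X,\qquad(\pi_s)_\sharp\Lambda_{X_i}\ge\lambda_s^{X_i}.
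\]
Any weak limit of $\lambda_s^{X_i}$ is concentrated on geodesics and has the same law of endpoints as $\lambda_s^X$. Since almost every pair is joined by a unique geodesic, this limit equals $\lambda_s^X$. Hence $(\pi_s)_\sharp\Lambda'\ge\lambda_s^X$. By Theorem \ref{th:bms}, the mass of $\lambda_s^X$ is $\omega_N\mm(X)-o(s)$. So, in total variation,
\begin{equation}\label{eq:tv}
\|(\pi_s)_\sharp\Lambda'-\lambda_s^X\|+\|(\pi_s)_\sharp\Lambda_X-\lambda_s^X\|=o(s).
\end{equation}

By \eqref{eq:tv} and shift invariance, the curves which fail to be geodesics on some interval $[js/2,js/2+s]\subset[-T,T]$, $j\in\mathbb Z$, have $\Lambda'$-measure at most $(4T/s)\,o(s)$. Therefore $\Lambda'$, like $\Lambda_X$, is concentrated on the Borel set of local geodesics. By (P2), $\pi_s$ is injective on this set, so it preserves total variation distances. Now \eqref{eq:tv} gives $\|\Lambda'-\Lambda_X\|=o(s)$, that is, $\Lambda'=\Lambda_X$.
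\end{proof}

Ergodic arguments are now available on these spaces. As an illustration, we extend a theorem of Yau \cite{Yau}.

\begin{corollary}
Let $X$ be a non-collapsed $\RCD(K,N)$ space without boundary and of finite volume. Then every continuous function on $X$ which is convex along all geodesics is constant.
\end{corollary}

\begin{proof}
Let $f$ be such a function. The map $\Phi_1$ preserves the finite measures $\Lv|_{\{|v|\le R\}}$. By Poincar\'e's recurrence theorem, almost every $\gamma_v$ returns to a bounded set at times tending to $+\infty$ and at times tending to $-\infty$. So the convex function $f\circ\gamma_v$ is constant. By Theorem \ref{th:flow}(i) and (ii), $f(x)=f(y)$ for a.e.\ $(x,y)$, and hence for all $(x,y)$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} L. Ambrosio, J. Bertrand, \emph{DC calculus}, Math. Z. 288 (2018).
\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014).
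\bibitem{AT} L. Ambrosio, D. Trevisan, \emph{Well-posedness of Lagrangian flows and continuity equations in metric measure spaces}, Anal. PDE 7 (2014).
\bibitem{BMS} E. Bru\`e, A. Mondino, D. Semola, \emph{The metric measure boundary of spaces with lower Ricci curvature bounds}, Geom. Funct. Anal. 33 (2023).
\bibitem{BNS} E. Bru\`e, A. Naber, D. Semola, \emph{Boundary regularity and stability for spaces with Ricci bounded below}, Invent. Math. 228 (2022).
\bibitem{BPS} E. Bru\`e, E. Pasqualetto, D. Semola, \emph{Rectifiability of $\RCD(K,N)$ spaces via $\delta$-splitting maps}, Ann. Fenn. Math. 46 (2021).
\bibitem{BS} E. Bru\`e, D. Semola, \emph{Constancy of the dimension for $\RCD(K,N)$ spaces via regularity of Lagrangian flows}, Comm. Pure Appl. Math. 73 (2020).
\bibitem{Cab} X. Cabr\'e, \emph{Nondivergent elliptic equations on manifolds with nonnegative curvature}, Comm. Pure Appl. Math. 50 (1997).
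\bibitem{CGP} E. Caputo, N. Gigli, E. Pasqualetto, \emph{Parallel transport on non-collapsed $\RCD(K,N)$ spaces}, J. Reine Angew. Math. (2025).
\bibitem{Che} J. Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999).
\bibitem{CN} T. H. Colding, A. Naber, \emph{Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications}, Ann. of Math. 176 (2012).
\bibitem{DPG} G. De Philippis, N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).
\bibitem{Deng} Q. Deng, \emph{H\"older continuity of tangent cones in $\RCD(K,N)$ spaces and applications to non-branching}, Geom. Topol. 29 (2025).
\bibitem{EKS} M. Erbar, K. Kuwada, K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. 201 (2015).
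\bibitem{G15} N. Gigli, \emph{On the differential structure of metric measure spaces and applications}, Mem. Amer. Math. Soc. 236 (2015).
\bibitem{G18} N. Gigli, \emph{Nonsmooth differential geometry}, Mem. Amer. Math. Soc. 251 (2018).
\bibitem{G23} N. Gigli, \emph{On the regularity of harmonic maps from $\RCD(K,N)$ to $\mathrm{CAT}(0)$ spaces and related results}, Ars Inven. Anal. (2023), Paper No. 5.
\bibitem{GM} N. Gigli, S. Mosconi, \emph{The abstract Lewy--Stampacchia inequality and applications}, J. Math. Pures Appl. 104 (2015).
\bibitem{GRS} N. Gigli, T. Rajala, K.-T. Sturm, \emph{Optimal maps and exponentiation on finite-dimensional spaces with Ricci curvature bounded from below}, J. Geom. Anal. 26 (2016).
\bibitem{GT} N. Gigli, L. Tamanini, \emph{Second order differentiation formula on $\RCD^*(K,N)$ spaces}, J. Eur. Math. Soc. 23 (2021).
\bibitem{Han} B.-X. Han, \emph{ABP estimate on metric measure spaces via optimal transport}, arXiv preprint (2024).
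\bibitem{Hon} S. Honda, \emph{A weakly second-order differential structure on rectifiable metric measure spaces}, Geom. Topol. 18 (2014).
\bibitem{Jiang} R. Jiang, \emph{Cheeger-harmonic functions in metric measure spaces revisited}, J. Funct. Anal. 266 (2014).
\bibitem{JLZ} R. Jiang, H. Li, H. Zhang, \emph{Heat kernel bounds on metric measure spaces and some applications}, Potential Anal. 44 (2016).
\bibitem{KLP} V. Kapovitch, A. Lytchak, A. Petrunin, \emph{Metric-measure boundary and geodesic flow on Alexandrov spaces}, J. Eur. Math. Soc. 23 (2021).
\bibitem{Kir} B. Kirchheim, \emph{Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. 121 (1994).
\bibitem{MN} A. Mondino, A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).
\bibitem{MS} A. Mondino, D. Semola, \emph{Lipschitz continuity and Bochner--Eells--Sampson inequality for harmonic maps from $\RCD(K,N)$ spaces to $\mathrm{CAT}(0)$ spaces}, arXiv:2202.01590.
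\bibitem{PP} G. Perelman, A. Petrunin, \emph{Quasigeodesics and gradient curves in Alexandrov spaces}, preprint.
\bibitem{Raj} T. Rajala, \emph{Local Poincar\'e inequalities from stable curvature conditions on metric spaces}, Calc. Var. Partial Differential Equations 44 (2012).
\bibitem{Sav} G. Savar\'e, \emph{Self-improvement of the Bakry--\'Emery condition and Wasserstein contraction of the heat flow in $\RCD(K,\infty)$ metric measure spaces}, Discrete Contin. Dyn. Syst. 34 (2014).
\bibitem{Stein} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.
\bibitem{St} K.-T. Sturm, \emph{On the geometry of metric measure spaces II}, Acta Math. 196 (2006).
\bibitem{WZ} Y. Wang, X. Zhang, \emph{An Alexandroff--Bakelman--Pucci estimate on Riemannian manifolds}, Adv. Math. 232 (2013).
\bibitem{Yau} S.-T. Yau, \emph{Non-existence of continuous convex functions on certain Riemannian manifolds}, Math. Ann. 207 (1974).
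\end{thebibliography}

\end{document}
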